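\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\os}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
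\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regular quadratic lattices are rare in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for all $d\ne2,4$ and $m\ge4$, only finitely many totally real number fields of degree $d$ admit a positive definite regular quadratic lattice of rank $m$. In degrees $4$ and $2$, the number of such fields of discriminant at most $X$ is $O(X^{\eps})$ and $O(X^{3/4+\eps})$, respectively. Thus they have density $0$ in every degree $d\ge2$. No hypothesis on class numbers or on zeros of $L$-functions is needed.
\end{abstract}

\keywords{regular quadratic form, universal quadratic form, totally real number field, diagonal group, isolation theorem}
\subjclass[2020]{11E12, 11E20, 11H46, 11R80, 37A17}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be a totally real number field with ring of integers $\os$. A positive definite quadratic $\os$-lattice is {\it regular} if it represents each element of $\os$ that it represents over all completions of $F$. The simplest examples of large rank are the {\it universal} lattices, which represent all totally positive elements of $\os$.

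The notion of regularity goes back to Dickson \cite{Di}. Up to scaling, there are finitely many regular ternary lattices over $\Z$ by Watson \cite{Wat}, and over any fixed $\os$ by Chan--Icaza \cite{CI}, whereas Earnest \cite{Ea} found infinitely many regular $\Z$-lattices of rank $4$. We will fix the rank and ask which fields admit a regular lattice at all.

This question has mostly been studied for universal lattices. Over real quadratic fields, their minimal rank is unbounded by Blomer--Kala \cite{BK}, and it exceeds any given bound for almost all fields by Kala--Yatsyna--\.Zmija \cite{KYZ}. It is at most $7$ only finitely often by Kim--Kim--Park \cite{KKP}, but at most $8$ infinitely often by Kim \cite{Ki}. Man \cite{Man} proved a density theorem for multiquadratic fields. Recently, Oller \cite{Ol} showed that the minimal rank is large for at least three quarters of the totally real cubic fields, Yatsyna \cite{Ya} that it is unbounded in each degree $d\ge2$, and Kala--Kominers--Oller--Yatsyna \cite{KKOY} determined all fields with a universal classical ternary form.

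Regular lattices of large rank were taken up by Kala--Park \cite{KP}. By \cite[Theorem 1.1]{KP}, every positive definite regular lattice of rank at least $4$ has a sublattice whose nonzero values form the set $\fa^{+}$ of totally positive elements of some ideal $\fa$. They deduced that the real quadratic fields with a regular lattice of rank between $4$ and $m$ have density $0$, provided that the generalized Riemann hypothesis holds and that almost all real quadratic fields have small class number \cite[Theorem 1.2]{KP}. Both hypotheses serve to replace $\fa$ by an ideal of small norm. They also raised the problem of higher degrees, where the continued fractions used in \cite{KYZ} are not available.

The aim of this paper is to remove both hypotheses and the restriction on the degree. In all degrees but two, density $0$ can be strengthened to finiteness.

\begin{thm}\label{thm:main}
Let $d\ne2,4$ and $m\ge4$. Only finitely many totally real number fields of degree $d$ admit a positive definite regular lattice of some rank between $4$ and $m$.
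\end{thm}

In particular, the minimal rank of a universal lattice tends to infinity with the discriminant in these degrees. In the remaining two degrees, we count the fields instead.

\begin{thm}\label{thm:count}
Let $m\ge4$ and $\eps>0$. Among the totally real fields of degree $d$ and discriminant at most $X$, the number of those that admit a positive definite regular lattice of some rank between $4$ and $m$ is
\[
O_{m,\eps}(X^{\eps})\quad\text{if }d=4,\qquad\qquad O_{m,\eps}(X^{3/4+\eps})\quad\text{if }d=2.
\]
\end{thm}

There are $\gg X$ real quadratic and $\gg X^{1/2}$ real biquadratic fields of discriminant at most $X$, so the fields in question have density $0$ in every degree $d\ge2$. Theorem \ref{thm:main} is false for $d=2$ and $m\ge8$ by \cite{Ki}. We do not know whether it holds for $d=4$.

Regularity will enter only through \cite[Theorem 1.1]{KP}. For positive integers $d,m,\mu$, let $\cF(d,m,\mu)$ be the set of totally real fields of degree $d$ that have a nonzero fractional ideal $\fa$ and a positive definite lattice $(L,Q)$ of rank at most $m$ with
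\begin{equation}\label{eq:hyp}
\mu\fa^{+}\subset Q(L)\subset\fa.
\end{equation}
The fields in the theorems above belong to $\cF(d,m,1)$, so it suffices to prove the following.

\begin{thm}\label{thm:general}
Let $d,m,\mu$ be positive integers and let $\eps>0$. Then:
\begin{itemize}
\item[(1)] If $d\ne2,4$, then $\cF(d,m,\mu)$ is finite.
\item[(2)] All but finitely many fields in $\cF(4,m,\mu)$ contain one of finitely many quadratic fields.
\item[(3)] The number of fields in $\cF(d,m,\mu)$ of discriminant at most $X$ is $O_{m,\mu,\eps}(X^{\eps})$ if $d=4$ and $O_{m,\mu,\eps}(X^{3/4+\eps})$ if $d=2$.
\end{itemize}
\end{thm}

To treat all ideal classes at once, we will view $\fa$ as a point in the space of lattices in $\R^{d}$ and study its orbit under the diagonal group. The key observation (Proposition \ref{prop:one}) is that lattices with the property \eqref{eq:hyp} can approach a limit only from one side. On the other hand, a unit group of rank at least $2$ lets us approach a limit from both sides. An analysis of degenerating lattices produces such a unit group, or another contradiction, unless $d=2$ or $4$.

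Several ingredients come from earlier work. The idea that vectors of bounded length span a lattice independent of the field is used in \cite{KKP} and by Kala--Yatsyna \cite{KY}. The first part of Lemma \ref{lem:siegel} is a form of an argument of Siegel (see Davenport \cite{Da}). Our use of units follows the isolation theorem of Cassels--Swinnerton-Dyer \cite{CS} and its dynamical version by Lindenstrauss--Weiss \cite{LW}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Point lattices}

To distinguish them from quadratic lattices, we call the subgroups $g\Z^{d}\subset\R^{d}$ with $g\in\mathrm{GL}_d(\R)$ {\it point lattices}. A sequence $\Lambda_k$ converges to $\Lambda$ if $\Lambda_k=g_k\Lambda$ with $g_k\to\Id$. We write $\lambda_1\le\dots\le\lambda_d$ for the successive minima. By Mahler's criterion, a set of point lattices of equal covolume is relatively compact if and only if $\lambda_1$ is bounded away from $0$ on it. Every lattice in a Euclidean space of dimension $n$ has a {\it reduced basis} $b_1,\dots,b_n$, by which we mean a basis with
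\begin{equation}\label{eq:red}
|x_1b_1+\dots+x_nb_n|\asymp_n\max_i|x_i|\lambda_i\qquad(x_1,\dots,x_n\in\R).
\end{equation}
For these facts and for Minkowski's second theorem, see \cite[Chapters V and VIII]{Ca}.

For a vector or a matrix $x$, we write $x\ge0$ if all its entries are nonnegative. We put $P:=\{x\in\R^{d}\mid x\ge0\}$, and $\Lambda^{+}$ is the set of points of $\Lambda$ in the interior of $P$. The rays through $\Lambda^{+}$ are dense in $P$. Let $A$ be the group of diagonal matrices with positive diagonal entries and $A^{1}$ its subgroup of determinant $1$.

For $I\subset[d]:=\{1,\dots,d\}$, let $\R^{I}$ be the span of the standard basis vectors $e_i$ with $i\in I$ and let $\pr_I$ be the orthogonal projection onto it. We say that $I$ is {\it $\Lambda$-rational} if $\Lambda\cap\R^{I}$ spans $\R^{I}$. In this case $\pr_J\Lambda$ is a point lattice in $\R^{J}$, where $J:=[d]\setminus I$.

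\begin{lem}\label{lem:lift}
Let $I$ be $\Lambda$-rational with complement $J$. Let $a_k\in A$ act trivially on $\R^{I}$, and assume that $a_k\pr_J\Lambda$ converges to $\Pi$. Then a subsequence of $a_k\Lambda$ converges to a point lattice $\Lambda'$ with $\Lambda'\cap\R^{I}=\Lambda\cap\R^{I}$ and $\pr_J\Lambda'=\Pi$.
\end{lem}

\begin{proof}
Take bases of $a_k\pr_J\Lambda$ that converge to a basis of $\Pi$ and lift them to $a_k\Lambda$. After reduction modulo $\Lambda\cap\R^{I}$, the lifts are bounded, so they converge along a subsequence. Now adjoin a fixed basis of $\Lambda\cap\R^{I}$.
\end{proof}

\subsection*{Number fields}

Number fields are considered up to isomorphism. Let $F$ be totally real with embeddings $\sigma_1,\dots,\sigma_d$, and put $\sigma:=(\sigma_1,\dots,\sigma_d)$. Let $\fa$ be a nonzero fractional ideal, let $a\in A$, and put $\Lambda:=a\sigma(\fa)$. We will use two properties of this point lattice:
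\begin{itemize}
\item[(F1)] All coordinates of a nonzero vector of $\Lambda$ are nonzero, and so are all coefficients of a nonzero linear form that is integral on $\Lambda$.
\item[(F2)] The diagonal matrices that map $\Q\Lambda$ into itself form a field isomorphic to $F$.
\end{itemize}
Indeed, every $\Q$-linear form on $F$ is $x\mapsto\operatorname{Tr}(\delta x)$ for some $\delta\in F$, and a diagonal matrix preserving $\sigma(F)$ is determined by its value at $\sigma(1)$.

\section{Covered point lattices}\label{sec:covered}

In this section we will formulate \eqref{eq:hyp} without reference to a field and show that it survives in limits. From now on, positive integers $N$ and $\mu$ are fixed.

\begin{defn}
A point lattice $\Lambda\subset\R^{d}$ is {\it covered} if there are a free $\Z$-module $M$ of rank at most $N$ and a tuple $q=(q_1,\dots,q_d)$ of positive semidefinite quadratic forms on $M\otimes\R$ such that
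\[
\mu\Lambda^{+}\subset q(M)\subset\Lambda.
\]
We denote the set of covered point lattices in $\R^{d}$ by $\Omega_d$.
\end{defn}

If \eqref{eq:hyp} holds and $N\ge dm$, then $\sigma(\fa)\in\Omega_d$, as we can take $M=L$ and $q_i=\sigma_i\circ Q$.

In general, the coordinates of $q$ with respect to a basis of $\Lambda$ are integer-valued quadratic forms with the same common radical as $q_1,\dots,q_d$. This radical is therefore defined over $\Q$. After dividing by it, we may assume that $q_1+\dots+q_d$ is positive definite.

\begin{lem}\label{lem:basic}
The set $\Omega_d$ is invariant under $A$ and under permutations of coordinates. Moreover:
\begin{itemize}
\item[(1)] $\Omega_d$ is a countable union of $A$-orbits.
\item[(2)] If $\Lambda\in\Omega_d$ and $I$ is $\Lambda$-rational with complement $J\ne\emptyset$, then $\pr_J\Lambda\in\Omega_{|J|}$.
\end{itemize}
\end{lem}

\begin{proof}
The invariance is clear.

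(1) Let $\Lambda=g\Z^{d}$ be covered by $(M,q)$. Then $g^{-1}P$ is the closed convex cone generated by the values of the quadratic map $g^{-1}q\colon M\to\Z^{d}$, and there are countably many such maps. The cone $g^{-1}P$ determines $g$ up to left multiplication by $A$ and by permutation matrices.

(2) By adding vectors of $\Lambda\cap\R^{I}$ with large positive coordinates in $I$, we see that $\pr_J(\Lambda^{+})=(\pr_J\Lambda)^{+}$. Hence $(M,\pr_J\circ\, q)$ covers $\pr_J\Lambda$.
\end{proof}

\begin{prop}\label{prop:one}
Let $\Lambda$ be a point lattice and let $g_k\to\Id$ be such that $g_k\Lambda\in\Omega_d$ for all $k$. Then $\Lambda\in\Omega_d$, and $g_k\ge0$ for all sufficiently large $k$.
\end{prop}

\begin{proof}
Since the hypothesis passes to subsequences, it suffices to show that $\Lambda\in\Omega_d$ and that $g_k\ge0$ along some subsequence.

Let $(M_k,q^{(k)})$ cover $g_k\Lambda$, and equip $M_k\otimes\R$ with the Euclidean norm given by $\|v\|^{2}:=\sum_iq^{(k)}_i(v)$. Choose a reduced basis $b_1^{(k)},b_2^{(k)},\dots$ of $M_k$. After passing to a subsequence, the rank of $M_k$ is constant, and there is $s$ such that $\|b^{(k)}_j\|$ is bounded for $j\le s$ and tends to infinity for $j>s$. Define $\iota_k\colon\Z^{s}\to M_k$ by $e_j\mapsto b^{(k)}_j$.

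The quadratic map $g_k^{-1}q^{(k)}\iota_k\colon\Z^{s}\to\Lambda$ is determined by its values at the vectors $e_i$ and $e_i+e_j$. These lie in a bounded, hence finite, subset of $\Lambda$. Along a further subsequence, this map is thus a fixed map $q$, i.e.,
\begin{equation}\label{eq:fixed}
q^{(k)}\iota_k=g_kq.
\end{equation}
Letting $k\to\infty$, we see that the components of $q$ are positive semidefinite.

Let $x\in\Lambda^{+}$. For large $k$ we have $g_kx\in(g_k\Lambda)^{+}$, so $\mu g_kx=q^{(k)}(v_k)$ for some $v_k\in M_k$. As $\|v_k\|$ is bounded, \eqref{eq:red} gives $v_k\in\iota_k(\Z^{s})$ for large $k$, and then $\mu x\in q(\Z^{s})$ by \eqref{eq:fixed}. Therefore $(\Z^{s},q)$ covers $\Lambda$.

Now \eqref{eq:fixed} shows, for every $k$ in our subsequence, that
\[
g_k(\mu\Lambda^{+})\subset g_kq(\Z^{s})\subset q^{(k)}(M_k)\subset P.
\]
Hence $g_kP\subset P$, i.e., $g_k\ge0$.
\end{proof}

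\section{Degenerating sequences}\label{sec:degenerate}

In this section we will use Proposition \ref{prop:one} to describe the short vectors of covered point lattices.

Let $\Lambda_k$ be any sequence of point lattices in $\R^{d}$, with reduced bases $b^{(k)}_1,\dots,b^{(k)}_d$. After passing to a subsequence, each ratio $\lambda_{r+1}(\Lambda_k)/\lambda_r(\Lambda_k)$ is bounded or tends to infinity. In the latter case we call $r$ a {\it gap}. Let $r_1<\dots<r_{s-1}$ be the gaps, and put $r_0:=0$ and $r_s:=d$. Let $D_k\in A$ have $i$th diagonal entry $\lambda_{r_l}(\Lambda_k)$ for $r_{l-1}<i\le r_l$, and write the matrix with columns $b^{(k)}_i$ as $E_kD_k$. By \eqref{eq:red}, we may also assume that $E_k$ converges to an invertible matrix $E$.

Let $W_l$ be the span of the first $r_l$ columns of $E$. It is the limit of the spans of $b_1^{(k)},\dots,b^{(k)}_{r_l}$, and we call $0=W_0\subset\dots\subset W_s=\R^{d}$ the {\it limit flag}. A {\it frame} of a subspace $W$ is a set $I\subset[d]$ for which $\pr_I\colon W\to\R^{I}$ is bijective. Every frame of $W_l$ contains a frame of $W_{l-1}$ and is contained in one of $W_{l+1}$.

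\begin{lem}\label{lem:siegel}
Let $\emptyset=I_0\subset\dots\subset I_s=[d]$ be frames of $W_0,\dots,W_s$. Then:
\begin{itemize}
\item[(1)] There are $a_k\in A$ such that a subsequence of $a_k\Lambda_k$ converges to a point lattice $\Lambda$ for which all $I_l$ are $\Lambda$-rational.
\item[(2)] Let $J:=[d]\setminus I_{s-1}$, and let $\pi_k$ be the projection onto $\R^{J}$ along the span of $b^{(k)}_1,\dots,b^{(k)}_{r_{s-1}}$. In \textup{(1)} we can arrange that $\lambda_d(\Lambda_k)^{-1}\pi_k\Lambda_k\to\pr_J\Lambda$.
\item[(3)] Assume that all $\Lambda_k$ are covered. If $v\in W_l$ vanishes on $I_{l-1}$ and is nonnegative on $I_l$, then $v\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
We permute the coordinates so that $I_l=[r_l]$ and use block matrices with blocks of sizes $r_l-r_{l-1}$. The leading minors of $E$ of sizes $r_l$ are nonzero. So for large $k$ we can write $E_k=R_kU_k$, where $R_k$ is block lower triangular with identity blocks on the diagonal and $U_k$ is block upper triangular. The factors converge to those of $E=RU$.

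(1) The block upper triangular matrix $D_k^{-1}U_kD_k$ has the same diagonal blocks as $U_k$. We can make it bounded by adding to each column an integral combination of the columns in earlier blocks. Along a subsequence, the resulting matrices converge to a block upper triangular matrix $U'$ with the same diagonal blocks as $U$. Put $\Lambda:=U'\Z^{d}$, so that all $I_l$ are $\Lambda$-rational. Then $D_k^{-1}U_kD_k\Z^{d}=p_k\Lambda$ with block upper triangular matrices $p_k\to\Id$, and
\[
D_k^{-1}\Lambda_k=g_k\Lambda,\qquad\text{where }g_k:=(D_k^{-1}R_kD_k)p_k.
\]
By the definition of gaps, $D_k^{-1}R_kD_k\to\Id$, and so $g_k\to\Id$.

(2) We have $\pi_k=\pr_JR_k^{-1}$. Hence $\lambda_d(\Lambda_k)^{-1}\pi_k\Lambda_k$ is generated by the columns of the last diagonal block of $U_k$, while $\pr_J\Lambda$ is generated by those of the last diagonal block of $U$.

(3) By Proposition \ref{prop:one}, for large $k$ we have $g_k\ge0$, and so
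\[
R_k(D_kp_kD_k^{-1})=D_kg_kD_k^{-1}\ge0.
\]
Conjugation by $D_k$ does not increase the absolute values of the entries of the block upper triangular matrix $p_k-\Id$. Therefore $D_kp_kD_k^{-1}\to\Id$ and $R\ge0$. The columns of $R$ indexed by $I_l\setminus I_{l-1}$ lie in $W_l$, and $\pr_{I_l}$ maps them to the corresponding standard basis vectors. So $v$ is a nonnegative combination of them.
\end{proof}

\begin{prop}\label{prop:flag}
If all $\Lambda_k$ are covered, then each $W_l$ has a basis consisting of nonnegative vectors with pairwise disjoint supports.
\end{prop}

\begin{proof}
We use induction on $l$ and write $v(j)$ for the $j$th coordinate of $v$. Let $u_1,\dots,u_p$ be such a basis of $W_{l-1}$, and choose $i_a$ in the support of $u_a$. Then $I:=\{i_1,\dots,i_p\}$ is a frame of $W_{l-1}$, which we extend to a frame $I'=I\cup\{j_1,\dots,j_t\}$ of $W_l$. Let $z_b\in W_l$ be the vector with $\pr_{I'}z_b=e_{j_b}$. By Lemma \ref{lem:siegel}(3), $z_b\ge0$.

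Suppose that $z_b(j)>0$. Then replacing $j_b$ by $j$ in $I'$ gives another frame $I''$ of $W_l$. For $c\ne b$, the vector $z_b(j)z_c-z_c(j)z_b$ vanishes on $I$ and is nonnegative on $I''$, so it is nonnegative. Its coordinate at $j_b$ is $-z_c(j)$, whence $z_c(j)=0$. Thus $z_1,\dots,z_t$ have disjoint supports.

Suppose in addition that $u_a(j)>0$. Then replacing $i_a$ by $j$ in $I$ gives a frame of $W_{l-1}$ contained in $I''$. The vector $z_b(j)u_a-u_a(j)z_b$ vanishes on this frame and is nonnegative on $I''$, so it is nonnegative. Hence the support of $z_b$ lies in that of $u_a$, and the ratio $z_b/u_a$ is maximal at $j$. This now applies to every $j$ in the support of $z_b$, so the ratio is constant there.

Consequently, each $z_b$ either has support disjoint from those of all $u_a$, or is a multiple of the restriction of one $u_a$ to a part of its support. We subtract all such restrictions from the $u_a$. The remaining vectors, together with $z_1,\dots,z_t$, form the required basis.
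\end{proof}

\section{Limits of ideals}\label{sec:limits}

In this section we will prove Theorem \ref{thm:general}(1). Let $d\ge2$, let $F_1,F_2,\dots$ be distinct fields in $\cF(d,m,\mu)$, and take $N=dm$. Let $\Lambda_k=\sigma(\fa_k)\in\Omega_d$ be the corresponding point lattices, and put
\[
\cL:=\bigcap_{n\ge1}\overline{\bigcup_{k\ge n}A\Lambda_k}.
\]
This set is closed and $A$-invariant. It is nonempty by Lemma \ref{lem:siegel}(1) and contained in $\Omega_d$ by Proposition \ref{prop:one}. For each $\Lambda\in\cL$ there are, along a subsequence, matrices $g_k$ with
\begin{equation}\label{eq:approx}
g_k\Lambda\in A\Lambda_k\qquad\text{and}\qquad g_k\to\Id.
\end{equation}

\begin{prop}\label{prop:half}
If $\Lambda\in\cL$ and $I\subsetneq[d]$ is $\Lambda$-rational, then $|I|\le d/2$.
\end{prop}

\begin{proof}
We may assume that $I\ne\emptyset$. Let $J$ be its complement, take $g_k$ as in \eqref{eq:approx}, and put $\varphi_k:=\pr_Jg_k^{-1}$. Composing $\varphi_k$ with a nonzero linear form that is integral on $\pr_J\Lambda$ gives one that is integral on $g_k\Lambda$. So $\varphi_k(e_i)\ne0$ for all $i$ by (F1), and
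\[
t_k:=\diag\big(|\varphi_k(e_1)|,\dots,|\varphi_k(e_d)|\big)
\]
lies in $A$. Note that $t_k\to\pr_J$. The columns of $\psi_k:=\varphi_kt_k^{-1}$ are unit vectors, so we may assume that $\psi_k\to\psi$. Then $\psi(e_i)\ne0$ for all $i$, and $\psi(e_j)=e_j$ for $j\in J$.

Consider the covered point lattices $t_kg_k\Lambda$. For $x\in\Lambda\cap\R^{I}$ we have $t_kg_kx\to0$. For all other $x\in\Lambda$, the identity $\psi_k(t_kg_kx)=\pr_Jx$ shows that $|t_kg_kx|\gg1$, uniformly in $x$ and $k$. Hence $|I|$ is a gap of this sequence, and the corresponding member of the limit flag is $\lim\ker\psi_k=\ker\psi$. By Proposition \ref{prop:flag}, it has a basis of $|I|$ vectors with disjoint supports. As it contains no $e_i$, each support has at least two elements.
\end{proof}

For $\emptyset\ne J\subset[d]$, let $T_J$ be the group of matrices in $A^{1}$ whose diagonal entries outside $J$ are $1$. Its Lie algebra is the Euclidean space $\{u\in\R^{J}\mid\sum_ju_j=0\}$. For $i,j\in[d]$, let $\chi_{ij}$ be the linear form $u_i-u_j$ on this space, so that conjugation by $\exp(u)$ multiplies the $(i,j)$ entry of a matrix by $e^{\chi_{ij}(u)}$. The next two lemmas are standard in proofs of isolation theorems.

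\begin{lem}\label{lem:baire}
Let $\cY$ be a nonempty compact set of point lattices that is a countable union of $T_J$-orbits. Then the stabilizer in $T_J$ of some element of $\cY$ is cocompact.
\end{lem}

\begin{proof}
We may replace $\cY$ by a minimal nonempty closed invariant subset. By Baire's theorem, there are a compact set $C\subset T_J$ and $\Lambda\in\cY$ such that $C\Lambda$ has nonempty interior in $\cY$. By minimality and compactness, finitely many translates of this interior cover $\cY$. Thus $T_J\Lambda=C'\Lambda$ for a compact set $C'\subset T_J$.
\end{proof}

\begin{lem}\label{lem:push}
Let $|J|\ge2$ and let $\Gamma$ be a cocompact subgroup of $T_J$. Let $g_k\to\Id$, and assume that each $g_k$ has a nonzero off-diagonal entry in a row or a column indexed by $J$. Then there are $\gamma_k\in\Gamma$ such that a subsequence of $\gamma_kg_k\gamma_k^{-1}$ converges to $\Id+Y$, where $Y\ne0$ and all $\chi_{ij}$ with $Y_{ij}\ne0$ are positive multiples of one nonzero linear form.
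\end{lem}

\begin{proof}
Let $\rho_k$ be the minimum of $-\log|(g_k)_{ij}|/\|\chi_{ij}\|$ over the positions with $\chi_{ij}\ne0$ and $(g_k)_{ij}\ne0$. Then $\rho_k\to\infty$, and we may assume that the minimum is always attained at the same position $(i_0,j_0)$. Let $u$ be the unit vector with $\chi_{i_0j_0}(u)=\|\chi_{i_0j_0}\|$, and choose $\gamma_k=\exp(\rho_ku+O(1))\in\Gamma$.

Entries with $\chi_{ij}=0$ are not changed by the conjugation. The other entries of $\gamma_kg_k\gamma_k^{-1}$ are
\[
\ll\exp\big(\rho_k(\chi_{ij}(u)-\|\chi_{ij}\|)\big).
\]
So they are bounded, and they tend to $0$ unless $\chi_{ij}$ is a positive multiple of $\chi_{i_0j_0}$. The entry at $(i_0,j_0)$ is bounded away from $0$.
\end{proof}

\begin{prop}\label{prop:two}
Let $I_0\subsetneq[d]$ be rational for some element of $\cL$ \textup{(}e.g., $I_0=\emptyset$\textup{)}. Then there are $\Lambda\in\cL$ and a partition $[d]=I\cup J$ with $I_0\subset I$ and $1\le|J|\le2$ such that $I_0$ and $I$ are $\Lambda$-rational, and such that $J$ is also $\Lambda$-rational if $|J|=2$.
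\end{prop}

\begin{proof}
Choose $\Lambda\in\cL$ and $I_0\subset I\subsetneq[d]$ such that $I_0$ and $I$ are $\Lambda$-rational and $|I|$ is as large as possible. Let $J$ be the complement of $I$ and put $e:=|J|$.

\smallskip
{\bf Claim 1.} {\it We may assume that the stabilizer $\Gamma$ of $\Lambda$ in $T_J$ is cocompact.}

\smallskip
{\it Proof.} Suppose that $T_J\pr_J\Lambda$ is not relatively compact. Then it contains a sequence with a gap, by Mahler's criterion. Lemma \ref{lem:siegel}(1), applied in $\R^{J}$, and Lemma \ref{lem:lift} give an element of $\cL$ for which $I_0$ and $I\cup J'$ are rational, where $\emptyset\ne J'\subsetneq J$. This contradicts the choice of $I$.

Hence, by Lemma \ref{lem:lift}, the closure $\cY$ of $T_J\Lambda$ is compact, and all its elements have the same covolume and the same intersection with $\R^{I}$. If $a\in A$ maps one element of $\cY$ to another, then $\det a=1$ and the restriction of $a$ to $\R^{I}$ is an automorphism of $\Lambda\cap\R^{I}$. This leaves countably many cosets $aT_J$. By Lemma \ref{lem:basic}(1), $\cY$ is therefore a countable union of $T_J$-orbits, and we replace $\Lambda$ by the element provided by Lemma \ref{lem:baire}. \qed

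\smallskip
If $e=2$, then $(\gamma-\Id)\Lambda\subset\Lambda$ spans $\R^{J}$ for any $\gamma\in\Gamma\setminus\{\Id\}$, so $J$ is $\Lambda$-rational. It remains to exclude $e\ge3$, which we assume from now on. We denote the diagonal entries of $\gamma\in\Gamma$ by $\gamma(1),\dots,\gamma(d)$.

\smallskip
{\bf Claim 2.} {\it If $\chi_{ij}\ne0$, then the group $\{\gamma(i)/\gamma(j)\mid\gamma\in\Gamma\}$ is dense in $\R_{>0}$.}

\smallskip
{\it Proof.} The group $\Gamma\cong\Z^{e-1}$ acts faithfully on $\pr_J\Lambda$. Let $E$ be the $\Q$-algebra of endomorphisms of $\Q\pr_J\Lambda$ that it generates. As $E\otimes\R$ embeds into the diagonal matrices of size $e$, the algebra $E$ is a product of totally real fields and $\dim E\le e$. The elements of $\Gamma$ are units of an order in $E$, so by Dirichlet's unit theorem, $E$ is a field of degree $e$. The diagonal entries indexed by $J$ are then its $e$ distinct embeddings.

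If only one of $i,j$ lies in $J$, then $\gamma\mapsto\gamma(i)/\gamma(j)$ is injective. If both do, then its kernel consists of units of a proper subfield of $E$ and has rank at most $e/2-1$. In both cases the image has rank at least $e/2>1$, so it is dense. \qed

\smallskip
Take $g_k$ as in \eqref{eq:approx}. If $I\ne\emptyset$, then applying (F1) to $g_kx$ for a nonzero $x\in\Lambda\cap\R^{I}$ shows that $g_k$ has a nonzero entry in $J\times I$. If $I=\emptyset$, then at most one $g_k$ is diagonal by (F2), as the fields $F_k$ are distinct. So Lemma \ref{lem:push} applies and gives $\gamma_k$ and $Y$.

The nonzero forms $\chi_{ij}$ are $u_i-u_j$, $u_i$, and $-u_j$ with $i,j\in J$. Since $e\ge3$, their gradients have pairwise different sign patterns, and so none is a positive multiple of another. Hence there is a position $(i,j)$ with $\chi_{ij}\ne0$ such that
\[
\gamma Y\gamma^{-1}=cY,\qquad\text{where }c=\gamma(i)/\gamma(j),
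\]
for all $\gamma\in\Gamma$. In particular, $Y$ is nilpotent, and $\Lambda':=(\Id+Y)\Lambda=\lim\gamma_kg_k\Lambda$ belongs to $\cL$. With $Y':=Y(\Id+Y)^{-1}$, we get
\[
\big(\Id+(c-1)Y'\big)\Lambda'=(\Id+cY)\Lambda=\gamma\Lambda'\in\Omega_d.
\]
By Claim 2, we can let $c$ tend to $1$ from above and from below. Proposition \ref{prop:one} then shows that the off-diagonal entries of $Y'$ are both nonnegative and nonpositive. This is a contradiction, as the nonzero nilpotent matrix $Y'$ is not diagonal.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:general}(1)$]
Assume that $\cF(d,m,\mu)$ is infinite, and apply Proposition \ref{prop:two} with $I_0=\emptyset$. By Proposition \ref{prop:half}, $d/2\le|J|\le2$, so $d\le4$. If $d=3$, then $|J|=2$ and $J$ is $\Lambda$-rational, contrary to Proposition \ref{prop:half}. Hence $d=2$ or $4$.
\end{proof}

\section{Quadratic subfields of quartic fields}\label{sec:quartic}

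In this section we will keep the notation of Section \ref{sec:limits} and take $d=4$.

\begin{proof}[Proof of Theorem $\ref{thm:general}(2)$]
If the assertion was false, we could choose the $F_k$ so that $F_k$ has no quadratic subfield of discriminant at most $k$. It thus suffices to show that infinitely many $F_k$ always share a quadratic subfield. We will pass to subsequences and renumber the embeddings freely.

\smallskip
{\bf Step 1.} {\it No sequence $a_k\Lambda_k$ with $a_k\in A$ has the gap $1$ or $3$.}

By Lemma \ref{lem:siegel}(1), a gap $r$ gives a set $I_0$ of size $r$ that is rational for an element of $\cL$. So $r\ne3$ by Proposition \ref{prop:half}. The same proposition shows that $|I|=|J|=2$ in Proposition \ref{prop:two}. For $r=1$ we would therefore get a rational set $I_0\cup J$ of size $3$, which is again impossible.

\smallskip
{\bf Step 2.} {\it Normalization.}

By Proposition \ref{prop:two}, some element of $\cL$ contains a nonzero vector with a vanishing coordinate. Hence, along a subsequence, the minimum of $|x_1x_2x_3x_4|$ on $\Lambda_k\setminus\{0\}$, divided by the covolume of $\Lambda_k$, tends to $0$. The minimum is attained, since the norms of the elements of $\fa_k$ form a discrete set. We replace $\Lambda_k$ by an element of $A\Lambda_k$ for which it is attained at a vector $w_k=(\pm1,\pm1,\pm1,\pm1)$. Then the covolume of $\Lambda_k$ tends to infinity, and $\lambda_1(a\Lambda_k)\ge1$ for all $a\in A^{1}$.

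By Step 1, $\lambda_2(\Lambda_k)$ is bounded and $\lambda_3(\Lambda_k)\to\infty$. So for large $k$, the first two vectors of a reduced basis generate a sublattice $\Xi_k\ni w_k$ of bounded covolume. Minkowski's second theorem and Step 1 also give:
\begin{itemize}
\item[$(*)$] If $a_k\in A^{1}$ and $a_k\Xi_k$ has bounded covolume, then $2$ is the only gap of $a_k\Lambda_k$, and for large $k$ the first two vectors of a reduced basis of $a_k\Lambda_k$ generate $a_k\Xi_k$.
\end{itemize}
The plane $\Q\Xi_k$ corresponds to a subspace $\alpha_k(\Q+\Q\xi_k)$ of $F_k$, where $\alpha_k$ corresponds to $w_k$.

\smallskip
{\bf Step 3.} {\it For large $k$, the field $K_k:=\Q(\xi_k)$ is quadratic.}

Suppose that $\xi_k$ has degree $4$ along a subsequence. The Pl\"ucker coordinates $p_{ij}$ of $\Xi_k$ are bounded and proportional to $\pm(\sigma_i\xi_k-\sigma_j\xi_k)$, so none of them vanishes. They satisfy
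\[
p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0,
\]
and each of the three products is invariant under $A^{1}$. We may assume that the first has the smallest absolute value, so that $|p_{13}p_{24}|\asymp|p_{14}p_{23}|$. Choose $a_k\in A^{1}$ such that the Pl\"ucker coordinates $p'_{ij}$ of $a_k\Xi_k$ satisfy
\[
|p'_{13}|=|p'_{14}|=|p'_{34}|=|p'_{23}|=:\rho.
\]
Then $\rho^{2}=|p_{14}p_{23}|\ll1$, $|p'_{24}|\asymp\rho$, and $|p'_{12}|\le\rho$. So $(*)$ applies, and the plane in the limit flag of $a_k\Lambda_k$ has nonzero Pl\"ucker coordinates at $13$, $14$, and $34$. But by Proposition \ref{prop:flag}, this plane is spanned by two vectors with disjoint supports, and its coordinate at $ij$ can be nonzero only if $i$ and $j$ lie in different supports. This cannot hold for all three pairs.

\smallskip
{\bf Step 4.} {\it Infinitely many $K_k$ coincide.}

Number the embeddings so that $\sigma_1=\sigma_2$ and $\sigma_3=\sigma_4$ on $K_k$. Then $\R\Xi_k$ is spanned by $\pr_{\{1,2\}}w_k$ and $\pr_{\{3,4\}}w_k$. By Proposition \ref{prop:flag}, for large $k$ it equals
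\[
W:=\R(1,1,0,0)+\R(0,0,1,1).
\]
Let $\Pi_k\subset\R^{2}$ be the image of $\Lambda_k$ under $x\mapsto(x_2-x_1,x_4-x_3)$, rescaled to covolume $1$. As $K_k$ acts on $\Q\Pi_k$ through $\diag(\sigma_1,\sigma_3)$, the diagonal matrices preserving $\Q\Pi_k$ form a field isomorphic to $K_k$.

Let $t_k>0$ be arbitrary. The matrices $a_k=\diag(t_k,t_k,t_k^{-1},t_k^{-1})$ preserve $W$ and the covolume of $\Xi_k$, so $(*)$ applies to them. We use Lemma \ref{lem:siegel}(1),(2) and Lemma \ref{lem:basic}(2), first with the frame $\{1,3\}$ of $W$ and then with the frame $\{2,3\}$. The two projections differ by the reflection $\kappa:=\diag(-1,1)$. We obtain a subsequence of $\diag(t_k,t_k^{-1})\Pi_k$ that converges to a point lattice $\Pi$ with $\Pi\in\Omega_2$ and $\kappa\Pi\in\Omega_2$.

Therefore the set $\cY:=\bigcap_n\overline{\bigcup_{k\ge n}A^{1}\Pi_k}$ is nonempty and compact, and $\cY\cup\kappa\cY\subset\Omega_2$. By Lemmas \ref{lem:basic}(1) and \ref{lem:baire}, some $\Pi\in\cY$ has a cocompact stabilizer $\Gamma$ in $A^{1}$. Choose $g_k\to\Id$ with $g_k\Pi\in A^{1}\Pi_k$. If infinitely many $g_k$ are diagonal, then the corresponding fields $K_k$ coincide.

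Otherwise, Lemma \ref{lem:push} gives $(\Id+Y)\Pi\in\cY$, where $Y$ has a single nonzero entry $y$, which is off the diagonal. Applying elements of $\Gamma$, we get $(\Id+cY)\Pi\in\cY$ for arbitrarily small $c>0$. Then Proposition \ref{prop:one} yields $y>0$. But it also applies to $\kappa(\Id+cY)\Pi=(\Id-cY)\kappa\Pi$ and yields $y<0$, a contradiction.
\end{proof}

\section{Counting in degrees $2$ and $4$}\label{sec:count}

In this section we will prove Theorem \ref{thm:general}(3). By part (2), it suffices to count the quadratic extensions $F\in\cF(2r,m,\mu)$ of a fixed totally real field $K\subset\R$ of degree $r\le2$. Let $\tau_\nu$, $1\le\nu\le r$, be the embeddings of $K$, where $\tau_1$ is the inclusion.

We regard $G:=\mathrm{GL}_2(\R)^{r}$ as a group of block diagonal matrices acting on $\R^{2r}$. Through the $\tau_\nu$, the module $\os_K^{2}$ becomes a point lattice $\Lambda_0\subset\R^{2r}$, whose stabilizer in $G$ is $\Gamma:=\mathrm{GL}_2(\os_K)$.

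\begin{lem}\label{lem:proper}
If $g_k\in G$ and $g_k\Lambda_0$ converges, then $g_k\gamma_k$ converges in $G$ for suitable $\gamma_k\in\Gamma$.
\end{lem}

\begin{proof}
Write $g_k\Lambda_0=h_k\Lambda$ with $h_k\to\Id$, and let $\omega$ be the matrix by which a generator of the ring $\os_K$ acts on $\R^{2r}$. The endomorphisms $h_k^{-1}\omega h_k$ of $\Lambda$ tend to $\omega$, so they equal $\omega$ for large $k$. Then $h_k\in G$, and the matrices $h_k^{-1}g_k$ lie in a single coset $g\Gamma$.
\end{proof}

Let $\cP$ be the space of pairs of distinct points of $\PP^{1}(\R)=\R\cup\{\infty\}$. The group $G$ acts on $\cP^{r}$ by M\"obius transformations. The two rows of the $\nu$th block of $g\in G$ are linear forms on $\R^{2}$. We denote their zeros by $x_\nu,y_\nu\in\PP^{1}(\R)$ and put $z(g):=(x_\nu,y_\nu)_\nu\in\cP^{r}$. Then $z(ag\gamma)=\gamma^{-1}z(g)$ for $a\in A$ and $\gamma\in\Gamma$.

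By Steinitz's theorem, there is an integer $c_K$, with $c_\Q=1$, such that every projective $\os_K$-module of rank $2$ has a free submodule of index at most $c_K$. Let $\cG$ be the set of $g\in G$ for which $g\Lambda_0$ is a subgroup of index at most $c_K$ in a covered point lattice, and put $Z:=z(\cG)$. By Lemma \ref{lem:basic} and Proposition \ref{prop:one}, the set $Z$ is countable, closed in $\cP^{r}$, and invariant under $\Gamma$ and under each exchange $x_\nu\leftrightarrow y_\nu$. We may assume that it is nonempty.

By Lemmas \ref{lem:siegel}(1) and \ref{lem:proper}, every sequence in $\cP^{r}$ has a subsequence whose terms can be moved by $\Gamma$ into one compact set. Hence there is a compact set $\cC\subset\cP^{r}$ whose interior meets every $\Gamma$-orbit, and we take it invariant under the exchanges. For a compact set $\cC'\subset\cP^{r}$, let $S(\cC')$ be the set of first coordinates $x_1$ of the points of $Z\cap\cC'$. The set $S:=S(\cC)$ is compact and countable.

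We use the angular metric on $\PP^{1}(\R)$. Let $n(V,\delta)$ be the least number of sets of diameter at most $\delta$ that cover a set $V$, and put $n(\delta):=n(S,\delta)$. Multiplying $\delta$ by a constant changes these numbers by a bounded factor. Since finitely many $\Gamma$-translates of $\cC$ cover $\cC'$, we have
\begin{equation}\label{eq:transl}
n(S(\cC'),\delta)\ll_{\cC'}n(\delta).
\end{equation}

We first examine $S$ near a point $x\in\PP^{1}(K)$. Choose $\rho\in\mathrm{GL}_2(K)$ with $\rho x=\infty$, and put
\[
S_b:=\{x_1\in S\mid b\le\rho x_1<b+1\},\qquad \cB:=\{b\in\Z\mid S_b\ne\emptyset\}.
\]

\begin{lem}\label{lem:cusp}
With implied constants that may depend on $\rho$, the following hold:
\begin{itemize}
\item[(1)] If $|b|$ is sufficiently large, then $n(S_b,\delta)\ll n(b^{2}\delta)$ for all $\delta>0$.
\item[(2)] If $r=2$, then $\#\{b\in\cB\mid|b|\le R\}\ll_\eps R^{\eps}$ for all $R\ge1$ and $\eps>0$.
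\end{itemize}
\end{lem}

\begin{proof}
Let $z\in Z\cap\cC$ have its first coordinate in $S_b$, where $|b|$ is large. Write $\rho z=(\xi,\eta,\xi',\eta')$, omitting the last two coordinates if $r=1$. Then $\xi=b+O(1)$, $\eta=O(1)$, and $(\xi',\eta')$ lies in a fixed compact subset of $\cP$. For a suitable nonzero ideal $\fd$ of $\os_K$, the group $\rho\Gamma\rho^{-1}$ contains the translations by $\fd$ and the multiplications by all units $u\equiv1\pmod{\fd}$. These maps preserve $\rho Z$.

(1) Choose $\beta\in\fd$ with $\tau_1\beta=b+O(1)$ and, if $r=2$, with $\tau_2\beta=O(1)$. The translation by $-\beta$ moves $\rho z$ into $\rho\cC'$ for a fixed compact set $\cC'$. So $\rho S_b-\tau_1\beta$ is a bounded subset of $\rho S(\cC')$. As $\rho^{-1}$ has Lipschitz constant $O(b^{-2})$ on $[b,b+1]$, the bound follows from \eqref{eq:transl}.

(2) Fix a unit $u\equiv1\pmod{\fd}$ with $\tau_1u=\lambda^{-1}$ and $\tau_2u=\lambda>1$. It acts on the torus $\R^{2}/\fd$, and
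\[
\Theta:=\{(\xi_1,\xi_2)\in\R^{2}/\fd\mid(\xi_1,\infty,\xi_2,\infty)\in\rho Z\}
\]
is compact, countable, and invariant under $u$. So is the difference set $\Theta-\Theta$. Every ergodic invariant probability measure on a countable set is supported on a periodic orbit. By the variational principle \cite[Chapter 8]{Wal}, $u$ thus has topological entropy $0$ on $\Theta-\Theta$.

Fix $\theta>0$ such that the nonzero points of $\fd\subset\R^{2}$ have length greater than $(\lambda+1)\theta$. By the vanishing of the entropy, there are $\ell\ge1$ and at most $\lambda^{\eps\ell}$ open subsets $O_i$ of the torus that cover $\Theta-\Theta$ and such that $u^{j}O_i$ has diameter at most $\theta$ for $0\le j<\ell$. Choose an open set $\Theta'\supset\Theta$ with $\Theta'-\Theta'\subset\bigcup_iO_i$. Since $\rho Z$ is closed and invariant under $\fd$, there is $C$ such that
\begin{equation}\label{eq:near}
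(\xi_1,\eta_1,\xi_2,\eta_2)\in\rho Z,\quad \xi_1,\xi_2\in\R,\quad\min_\nu|\xi_\nu-\eta_\nu|\ge C\qquad\Longrightarrow\qquad(\xi_1,\xi_2)\in\Theta'.
\end{equation}

Now let $R$ be large. For each $b\in\cB$ with $R<|b|\le2R$, choose $z$ as above and put $\zeta_b:=\xi-\eta=b+O(1)$. After an exchange, $\xi'$ is finite, and $|\xi'-\eta'|\gg1$. We apply \eqref{eq:near} to $u^{n}(\xi,\eta,\xi',\eta')$ and to $u^{n}(\eta,\xi,\xi',\eta')$ and subtract. For a sufficiently large constant $n_0$, this gives
\[
(\lambda^{-n}\zeta_b,0)\in\bigcup_iO_i\qquad\text{for }n_0\le n\le n_1:=\lfloor\log_\lambda R\rfloor-n_0.
\]
For $n=n_0,n_0+\ell,n_0+2\ell,\dots$ up to $n_1$, record the index of a set $O_i$ containing this point. There are $O(R^{\eps})$ possible records. If $b$ and $b'$ have the same record, then $(\lambda^{-n}(\zeta_b-\zeta_{b'}),0)$ is within distance $\theta$ of $\fd$ for all $n_0\le n\le n_1$. By the choice of $\theta$, we get $\lambda^{-n}|\zeta_b-\zeta_{b'}|\notin(\theta,\lambda\theta]$ for these $n$, and so $|b-b'|\ll1$ or $|b-b'|\gg R$. Hence each record belongs to $O(1)$ values of $b$. Summing over dyadic ranges finishes the proof.
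\end{proof}

\begin{prop}\label{prop:dim}
Let $s>1/2$ if $r=1$, and let $s>0$ if $r=2$. Then $n(\delta)\ll\delta^{-s}$ for $0<\delta\le1$.
\end{prop}

\begin{proof}
Put $\Phi(\delta):=\sup_{\delta\le\delta'\le1}\delta'^{s}n(\delta')$, which is finite. We will show that for all $x\in S$ and $\epsilon>0$, there are an open neighbourhood $U$ of $x$ and a constant $C$ with
\begin{equation}\label{eq:local}
\delta^{s}n(S\cap U,\delta)\le C+\epsilon\,\Phi(\delta)\qquad(0<\delta\le1).
\end{equation}
This suffices. Indeed, take $\epsilon=2^{-j-1}$ at the $j$th point of the countable set $S$ and pass to a finite subcover. We get $\delta^{s}n(\delta)\le C'+\Phi(\delta)/2$ for all $\delta\le1$. As $\Phi$ is nonincreasing, it follows that $\Phi(\delta)\le C'+\Phi(\delta)/2$, so $\Phi$ is bounded.

First let $x\in\PP^{1}(K)$, and let $U$ be given by $|\rho x_1|>b_0+1$ for a large $b_0$. The series $\sum_{0\ne b\in\cB}|b|^{-2s}$ converges, because $s>1/2$ if $r=1$, and by Lemma \ref{lem:cusp}(2) if $r=2$. By Lemma \ref{lem:cusp}(1), the sets $S_b$ with $b_0\le|b|\le\delta^{-1/2}$ contribute
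\[
\ll\Phi(\delta)\sum_{b\in\cB,\ |b|\ge b_0}|b|^{-2s}
\]
to the left side of \eqref{eq:local}. This is at most $\epsilon\,\Phi(\delta)$ if $b_0$ is large enough. The rest of $S\cap U$ can be covered by $O(\delta^{-s})$ sets of diameter $\delta$. For $r=1$, this holds because it lies within distance $O(\delta^{1/2})$ of $x$. For $r=2$, it consists of $O(\delta^{-s})$ sets $S_b$ with $\delta^{-1/2}<|b|\le\delta^{-1}$, each of diameter $O(\delta)$, and of a set within distance $O(\delta)$ of $x$.

Now let $x\notin\PP^{1}(K)$. Let $h_t\in G$ act on the first plane by $(p,q)\mapsto(e^{t}(p-xq),e^{-t}q)$, and trivially on the second one if $r=2$. We claim that $\lambda_1(h_t\Lambda_0)$ does not tend to $0$ as $t\to\infty$. If the images under $h_t$ of two vectors of $\os_K^{2}$ have length less than $1$, then their determinant has all conjugates in $(-1,1)$, and so it vanishes. If the claim was false, then for each large $t$ these short vectors would span one $K$-line. This line is locally constant in $t$, hence a fixed line $K(p,q)$. But if $\alpha(p,q)\in\os_K^{2}$ is nonzero, then $|N_{K/\Q}\alpha|\gg1$, so the product of the lengths of the $r$ components of its image is $\gg e^{t}|p-xq|\to\infty$. This proves the claim.

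By Mahler's criterion and Lemma \ref{lem:proper}, there are arbitrarily large $t$ for which $h_t=g_t\gamma_t$, where $\gamma_t\in\Gamma$ and $g_t$ lies in a compact subset of $G$ that depends only on $x$. For such $t$, put $U:=(x-e^{-2t},x+e^{-2t})$. On the first pair of coordinates, $h_t$ acts by $\xi\mapsto e^{2t}(\xi-x)$. For $z\in Z\cap\cC$ with $x_1\in U$, it maps $x_1$ into $(-1,1)$ and $y_1$ close to $\infty$. So $\gamma_tz$ lies in a compact set $\cC'$ independent of $t$, and $h_t(S\cap U)\subset(-1,1)\cap g_tS(\cC')$. Now \eqref{eq:transl} gives
\[
\delta^{s}n(S\cap U,\delta)\ll_x\delta^{s}n(e^{2t}\delta)\ll1+e^{-2st}\Phi(\delta),
\]
and \eqref{eq:local} follows by taking $t$ large.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:general}(3)$]
Let $F\in\cF(2r,m,\mu)$ be a quadratic extension of $K$ of discriminant at most $X$, and let $\fa$ be as in \eqref{eq:hyp}. Number the embeddings so that $\sigma_{2\nu-1}$ and $\sigma_{2\nu}$ extend $\tau_\nu$. Choose a submodule $\os_K\alpha+\os_K\beta$ of index at most $c_K$ in $\fa$. Its image under $\sigma$ is $g\Lambda_0$, where the blocks of $g\in\cG$ have the rows $(\sigma_i\alpha,\sigma_i\beta)$. After a change of the basis $\alpha,\beta$, we have $z(g)\in Z\cap\cC$. If we scale the rows of $g$ to length $1$, we thus get a matrix in a fixed compact subset of $G$.

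\smallskip
{\it Degree $4$.} The point $x_1=-\sigma_1(\beta/\alpha)\in S$ generates $\sigma_1(F)$ over $K$, so it determines $F$. By Minkowski's second theorem, there is $\omega\in\os\setminus K$ whose conjugates are $O(X^{1/2})$. Multiplication by $c_K!\,\omega$ preserves $\os_K\alpha+\os_K\beta$ and is given by a nonscalar matrix over $\os_K$. This matrix is diagonalized by $g$, so it fixes $x_1$ and the conjugates of its entries are $O(X^{1/2})$. Hence $x_1$ is a root of a nonzero polynomial over $\Z$ of degree at most $4$ with coefficients $O(X)$. By Liouville's inequality, distinct numbers of this kind have distance $\gg X^{-C}$ for an absolute constant $C$. Proposition \ref{prop:dim} now bounds the number of fields by $O(X^{Cs})$ for every $s>0$.

\smallskip
{\it Degree $2$.} Put $H:=X^{1/2}$. The form $f(p,q):=N_{F/\Q}(p\alpha+q\beta)/N\fa$ is integral and primitive, and its discriminant is that of $F$. Its zeros $x,y\in S$ satisfy $(x,y)\in\cC$, so its coefficients are $O(H)$. Let $\hat x,\hat y\in\R^{2}$ be unit vectors representing $x,y$, and identify binary quadratic forms with $\R^{3}$. The linear forms $f'\mapsto f'(\hat x)$ and $f'\mapsto f'(\hat y)$ are bounded and uniformly independent, with common kernel $\R f$. Together they map $\Z^{3}$ onto a point lattice $\Pi\subset\R^{2}$ of covolume $\asymp|f|^{-1}\gg H^{-1}$.

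The minima of $\Pi$ in the maximum norm satisfy $\lambda_2\ll1$ and $\lambda_1\lambda_2\gg H^{-1}$. If, say, the first coordinate of a shortest vector is $\pm\lambda_1$, then the box $(-\lambda_1,\lambda_1)\times(-\lambda_2,\lambda_2)$ contains no nonzero point of $\Pi$. In either case, we find integral powers $u_1,u_2$ of $2$ with
\[
H^{-1}\ll u_1,u_2\ll1,\qquad u_1u_2\gg H^{-1},\qquad \Pi\cap\big((-u_1,u_1)\times(-u_2,u_2)\big)=\{0\}.
\]
Let $f'$ be the form attached to another of our fields, with zeros $x',y'$. Then $f'\notin\R f$, while $|f'(\hat x)|\ll H\dist(x,x')$ and $|f'(\hat y)|\ll H\dist(y,y')$. So for a small constant $c>0$, we cannot have both $\dist(x,x')\le cu_1/H$ and $\dist(y,y')\le cu_2/H$. By Proposition \ref{prop:dim}, the number of fields with a given pair $(u_1,u_2)$ is therefore at most
\[
n(cu_1/H)\,n(cu_2/H)\ll\big(H^{2}/(u_1u_2)\big)^{s}\ll X^{3s/2}
\]
for every $s>1/2$. There are $O((\log 2X)^{2})$ pairs, and the bound follows.
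\end{proof}

We end with some remarks on the scope of these results. They extend to lattices with a \textbf{bounded number of exceptions}. Let $E(L)$ be the set of elements that are represented by $L$ locally but not globally. The Watson transformations in the proof of \cite[Theorem 1.1]{KP} are chosen by local conditions only, and they do not enlarge $E(L)$ by \cite[Lemma 4.3]{KP}. So every positive definite lattice $L$ of rank $m\ge4$ has a sublattice $L'$ with $E(L')\subset E(L)$ whose nonzero locally represented elements form a set $\fa^{+}$. If $E(L)$ has at most $t$ classes modulo squares of units, then adding to $L'$ an orthogonal summand $\langle\alpha\rangle$ for each class $\alpha$ in $E(L')$ shows that $F\in\cF(d,m+t,1)$. Thus for fixed $d\ne2,4$ and $m\ge4$, the least possible number of such classes tends to infinity with the discriminant of $F$.

\medskip

In \textbf{degree $4$}, the proof of Theorem \ref{thm:main} stops at limits that split into two planes, where the available units have rank $1$ and Claim 2 fails. A similar contrast between two and more real places appears in Tomanov's work on orbit closures in Hilbert modular spaces \cite{To}. In \textbf{degree $2$}, the fields $\Q(\sqrt{n^{2}-1})$ with $n^{2}-1$ squarefree give the lower bound $\gg X^{1/2}$ in Theorem \ref{thm:count} for $m\ge8$ by \cite{Ki}. We expect $1/2$ to be the true exponent, but we have not proved this.

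\medskip

Finally, our arguments rely on \textbf{compactness} in a fixed dimension. They give no explicit bound for the discriminants in Theorem \ref{thm:main}, and they leave open whether a regular lattice of a given rank $m\ge4$ can exist over fields of arbitrarily large degree.

\end{document}
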